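\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sll}{\mathfrak{sl}_{2}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\hC}{\hat{C}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\mathrm{wt}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\bf On simple conformal Lie algebras of superlinear growth\\[3pt]
and vertex operator algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

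\begin{abstract}
We study simple conformal Lie algebras which are positively graded by a
Virasoro element, have finite-dimensional homogeneous subspaces and
admit a nondegenerate central term. We prove that such an algebra
either has linear growth or is the quotient of a uniquely determined
vertex operator algebra by its vacuum line. Beyond linear growth, the
singular part of the operator product expansion therefore produces a
normally ordered product on the same space. This gives a converse to a
theorem of D'Andrea. We also relate the enveloping vertex algebras of
these conformal Lie algebras to permutation orbifolds.
\end{abstract}

\section{Introduction}
Many infinite-dimensional Lie algebras are spanned by the coefficients
of mutually local fields. The commutators of such fields are recorded
by a conformal Lie algebra, also called a Lie conformal algebra or a
vertex Lie algebra (\cite{kac1}, \cite{pr}). Every conformal Lie
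algebra $C$ generates a vertex algebra $V_{C}$. In \cite{li-g},
building on \cite{gkk}, Li made this construction equivariant under a
group $\Gamma$ and used it to associate vertex algebras and
quasimodules with generalized twisted affine Lie algebras. To know the
reach of such constructions one would like to know the simple conformal
Lie algebras.

Those of finite rank were classified by D'Andrea and Kac \cite{dk}:
they are the Virasoro algebra and the current algebras of simple Lie
algebras. In \cite{kac2}, Kac asked for the simple conformal algebras
of finite growth. The basic examples of infinite rank are $gc_{N}$ and
its classical subalgebras \cite{bkl}, which include the linear
$W$-algebras of \cite{prs} and have linear growth. The associative case
of linear growth was settled by Kolesnikov \cite{ko}. Classification
results for Lie algebras of infinite rank, such as \cite{xyl}, assume a
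bound on the growth.

Much larger examples come from vertex algebras themselves. D'Andrea
\cite{da} proved that a noncommutative simple vertex algebra, with its
normally ordered product forgotten, is a central extension of a simple
conformal Lie algebra. The same examples occur in physics as the
single-particle symmetries of symmetric orbifolds \cite{gg}. They look
rather special, as a conformal Lie algebra has no visible reason to be
closed under a normally ordered product.

In this paper we show that, under the usual assumptions of conformal
field theory, D'Andrea's examples and a degenerate form of them with
central charge zero are the only ones beyond linear growth. Let $\hC$
be a conformal Lie algebra graded by a Virasoro element, with
finite-dimensional homogeneous subspaces
$\hC_{(0)}=\C\kk,\ \hC_{(1)},\ \hC_{(2)},\dots$ and with
$L(1)\hC_{(1)}=0$. Assume that the central term is nondegenerate and
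that $C=\hC/\C\kk$ is simple. Our main result (Theorem \ref{tmain})
states:

\begin{quote}
{\em Either $\dim C_{(n)}=O(n)$, or $C\cong V/\C\vac$ for a uniquely
determined vertex operator algebra $V$ of CFT type.}
\end{quote}

No upper bound on the growth is imposed, and we assume neither finite
generation nor unitarity. It follows that the growth of $C$ is either
at most linear or at least $e^{\varepsilon\sqrt{n}}$. In this class,
Kac's problem is thus confined to linear growth, and the classification
problem for all larger algebras becomes one about vertex operator
algebras. We do not classify the algebras of linear growth here, and we
do not treat degenerate central terms.

The proof has two parts. With the help of the central term we let all
modes, including the creation modes, act on $C$ by Toeplitz operators.
The failure of this action to be a representation is a curvature
tensor. This point of view comes from the K\"ahler geometry of loop
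groups \cite{fr} and of the Virasoro group \cite{br}. If the modes that
preserve the vacuum act densely on $C$, the curvature is that of a
projective space, and it can be cancelled by adjoining one vector. The
result is the vertex operator algebra $V$.

If these modes do not act densely, there is a linear relation among
their matrix coefficients. For simple vertex operator algebras such
relations are excluded by nondegeneracy in the sense of \cite{ek}, which
was proved in \cite{li-n}. We show that a single relation forces linear
growth. It first makes certain quadratic expressions in the Virasoro
operators vanish on most of $C$. These expressions are the
differentiators of Billig and Futorny \cite{bf}. The step rests on a
dimension count that supplies vectors with no coupling to low weights;
a count of this kind is also used in \cite{hy}. We then calculate
modulo operators of linearly growing rank.

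The paper is arranged as follows. Section 2 sets up conformal Lie
algebras of CFT type and their modes. Section 3 constructs the vertex
operator algebra in the dense case, and Section 4 proves linear growth
in the other case. Section 5 contains the main theorem and its
consequences for permutation orbifolds and $\Gamma$-vertex algebras.

\section{Conformal Lie algebras of CFT type and their modes}
In this section we fix the setting and we prove two lemmas on the
action of $\sll$. All vector spaces are over $\C$.

We denote the products of a conformal Lie algebra by $u_{n}v$
$(n\ge 0)$ and its translation operator by $T$. The associated Lie
algebra is spanned by elements $u(n)$, $n\in\Z$, linear in $u$, with
$(Tu)(n)=-nu(n-1)$ and
\begin{equation}\label{ecomm}
[u(m),v(n)]=\sum_{i\ge 0}\binom{m}{i}(u_{i}v)(m+n-i).
\end{equation}

\begin{de}\label{dcft}
A {\em conformal Lie algebra of CFT type} is a conformal Lie algebra
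$\hC=\bigoplus_{n\ge 0}\hC_{(n)}$, with $\dim\hC_{(n)}<\infty$,
together with a vector $\omega\in\hC_{(2)}$ and a basis vector $\kk$ of
the one-dimensional space $\hC_{(0)}$, such that
$$T\kk=0,\qquad \omega_{0}=T,\qquad
\omega_{1}|_{\hC_{(n)}}=n,\qquad \omega_{2}\hC_{(1)}=0.$$
\end{de}

Fix such an algebra. Then $\kk$ is central, and we set $C=\hC/\C\kk$.
As a vector space we identify $C$ with $\bigoplus_{n\ge 1}\hC_{(n)}$,
and we write $C_{\le r}=\bigoplus_{n\le r}C_{(n)}$. Skew symmetry gives
$\omega_{2}\omega=0$, so the elements $L(n)=\omega(n+1)$ satisfy the
Virasoro relations. Writing $\omega(p)=\sum p_{n}\omega(n)$ for a
polynomial $p=\sum p_{n}t^{n}$, we have
\begin{equation}\label{evir}
[\omega(p),\omega(q)]=\omega(p'q-pq').
\end{equation}
By $\sll$ we always mean the span of $L(-1),L(0),L(1)$, with Casimir
element
$$\Delta=L(0)(L(0)-1)-L(-1)L(1).$$
The subspace $C$ is an $\sll$-module with positive weights. Hence it is
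a direct sum of simple Verma modules:
$$C=\bigoplus_{h\ge 1}\C[T]Q_{h},\qquad Q_{h}=C_{(h)}\cap\ker L(1).$$

\begin{de}
We say that $\hC$ is {\em nondegenerate} if for every $h$ the pairing
$Q_{h}\times Q_{h}\rightarrow\C\kk$, $(a,b)\mapsto a_{2h-1}b$, is
nondegenerate.
\end{de}

{\em From now on $\hC$ is nondegenerate and $C\ne 0$.} Let $\Lie$ be
the Lie algebra associated with $\hC$. For $a\in Q_{h}$ set
$a[m]=a(m+h-1)$. The elements $a[m]$, with $a$ running through bases of
the $Q_{h}$, together with $\kk=\kk(-1)$, form a basis of $\Lie$. We
have
$$[L(j),a[m]]=((h-1)j-m)\,a[m+j]\qquad (j=0,\pm 1),$$
and $\Delta$ acts on $a[m]$ as $h(h-1)$.

Let $V_{\hC}(\ell)$ be the enveloping vertex algebra in which $\kk$ is
identified with $\ell\vac$ (see \cite{pr}), and set $M=V_{\hC}(1)$.
This is a vertex operator algebra containing $\hC$, with
$M_{(0)}=\C\vac$ and $L(1)M_{(1)}=0$. By \cite{li-f} and \cite{fhl}, it
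has a unique invariant bilinear form $(\cdot,\cdot)$ with
$(\vac,\vac)=1$, and this form is symmetric. The adjoint of
$X\in\Lie$ is $X^{*}$, where
$$a[m]^{*}=(-1)^{h}a[-m],\qquad \kk^{*}=\kk$$
defines an anti-involution of $\Lie$ (see \cite{b}, \cite{dlm}). The
form may be degenerate on $M$, but it is nondegenerate on $C$ because
$a_{2h-1}b=(-1)^{h}(a,b)\kk$ for $a,b\in Q_{h}$. Skew symmetry and
invariance give, for $b,c,v\in M$,
\begin{equation}\label{erotate}
(c,Y(v,x)b)=\left(Y\big(e^{-xL(1)}(-x^{-2})^{L(0)}b,-x^{-1}\big)
e^{xL(1)}c,\;v\right).
\end{equation}
For $a\in Q_{h}$, $b\in Q_{h'}$, $c\in Q_{l}$, define a scalar
$\gamma(c,a,b)$ by
$$(c,Y(a,x)b)=\gamma(c,a,b)\,x^{l-h-h'}.$$
By invariance and (\ref{erotate}), a permutation of the three arguments
changes $\gamma$ at most by a sign, which depends only on the weights.

Let $\Pp$ be the subalgebra of $\Lie$ spanned by the $u(n)$ with
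$n\ge 0$, that is, by the $a[m]$ with $m>-h$. It acts on $\hC$ and on
$C$. Set
$$\g=\Pp\cap\Pp^{*}=\bigoplus_{h\ge 1}\g_{h},\qquad
\g_{h}=\mathrm{span}\{a[m]\;|\;a\in Q_{h},\ |m|<h\}.$$
For nonzero $a\in Q_{h}$, the span $\g(a)$ of $a(0),\dots,a(2h-2)$ is a
simple $\sll$-module of dimension $2h-1$. The $\g_{h}$ are the isotypic
components of $\g$.

\begin{lem}\label{ltriangle}
Let $a\in Q_{h}$, $b\in Q_{h'}$, let $1\le l<h+h'$ and set
$r=h+h'-l-1$. For $c\in Q_{l}$ we have
\begin{equation}\label{ezero}
(T^{r}c,a_{0}b)=(2h-2)(2h-3)\cdots(2h-1-r)\,\gamma(c,a,b),
\end{equation}
which vanishes if $l\le h'-h$. Suppose that $l>|h-h'|$, and write the
component of $a_{0}b$ in $\C[T]Q_{l}$ as $T^{r}z_{l}(a,b)$. Then
$$(c,z_{l}(a,b))=\kappa\,\gamma(c,a,b)$$
with a nonzero constant $\kappa$ depending only on $h,h',l$. Moreover,
$b(r)\in\g$, the $\g_{l}$-component of $[a(0),b(r)]$ is
$(-1)^{r}r!\,z_{l}(a,b)(0)$, and
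$\g(z_{l}(a,b))\subset[\g(a),\g(b)]$.
\end{lem}

\begin{proof}
Formula (\ref{ezero}) follows from $[L(1),a_{j}]=(2h-2-j)a_{j+1}$. The
product in it is nonzero exactly when $r\le 2h-2$, that is, when
$l>h'-h$. Since $(T^{r}c,T^{r}z)$ is a fixed nonzero multiple of
$(c,z)$ for $c,z\in Q_{l}$, we get the constant $\kappa$. The condition
$l>h-h'$ means $r\le 2h'-2$, so $b(r)\in\g$. By (\ref{ecomm}),
$[a(0),b(r)]=(a_{0}b)(r)$, and $(T^{r}z)(r)=(-1)^{r}r!\,z(0)$. Finally,
$[\g(a),\g(b)]$ is an $\sll$-submodule of $\g$, so it contains the
isotypic components of its elements.
\end{proof}

For $\tau=\sum_{i}c_{i}\otimes b_{i}\in C\otimes C$, define
$$\varphi_{\tau}(X)=\sum_{i}(c_{i},Xb_{i})\qquad\mbox{for }X\in U(\Lie).$$
We say that $\tau$ has {\em degree} $d$ if it can be written with
$\wt b_{i}-\wt c_{i}=d$ for all $i$.

\begin{lem}\label{lcasimir}
Let $\tau\ne 0$ have degree $d$ and let $p$ be a nonzero polynomial.
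There is a nonzero $\tau'$ of degree $d$ such that
$\varphi_{\tau}\circ p(\Delta)=\varphi_{\tau'}$ on $\Lie$.
\end{lem}

\begin{proof}
We have $\varphi_{\tau}([L(j),X])=\varphi_{\delta_{j}\tau}(X)$, where
$\delta_{j}=L(-j)\otimes 1-1\otimes L(j)$. Hence
$\varphi_{\tau}\circ\Delta=\varphi_{\Delta'\tau}$, where $\Delta'$
preserves the degree and equals $T\otimes T$ plus terms that do not
raise the total weight. As $T\otimes T$ is injective,
$\tau'=p(\Delta')\tau$ is nonzero.
\end{proof}

\begin{de}
We say that $\hC$ is {\em full} if $\varphi_{\tau}|_{\g}\ne 0$ for every
nonzero $\tau\in C\otimes C$.
\end{de}

\begin{rem}\label{rdense}
The homogeneous linear maps $C_{\le n}\rightarrow C$ of a given degree
form a finite-dimensional space. By linear duality, if $\hC$ is full,
then for every $n$ each homogeneous endomorphism of $C$ agrees on
$C_{\le n}$ with an element of $\g$.
\end{rem}

\section{Vertex operator algebras from full conformal Lie algebras}
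In this section we show that if $\hC$ is full, then the space
$\C\vac\oplus C$ is a vertex operator algebra. Simplicity of $C$ is not
needed here.

For $X\in\Lie$ the vector $X\vac\in M$ lies in $\hC$. Write
$$X\vac=\epsilon(X)\vac+\ov{X}\qquad\mbox{with }\epsilon(X)\in\C,\
\ov{X}\in C.$$
Then $\ov{u(-1)}=u$ for $u\in C$, and $\ov{X}=0$ if and only if
$X\in\Pp+\C\kk$. Define an operator $\pi(X)$ on $C$ by
$$(\pi(X)u,v)=(Xu,v)-\epsilon(X)(u,v)\qquad\mbox{for }u,v\in C.$$
The adjoint of $\pi(X)$ is $\pi(X^{*})$, and $\pi(\kk)=0$. On $\Pp$ the
map $\pi$ is the natural representation, so by taking adjoints we see
that it is also a representation of $\Pp^{*}$. Pairing the equality
$XZ\vac-ZX\vac=[X,Z]\vac$ with $\vac$ and with $C$, we obtain
\begin{align}
\epsilon([X,Z])&=(\ov{X^{*}},\ov{Z})-(\ov{Z^{*}},\ov{X}),\label{eeps}\\
\ov{[X,Z]}&=\pi(X)\ov{Z}-\pi(Z)\ov{X}.\label{etorsion}
\end{align}

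For $X,Z\in\Lie$ and $u,v\in C$, set
$$K(X,Z)=[\pi(X),\pi(Z)]-\pi([X,Z]),\qquad R(u,v)=K(u(-1)^{*},v(-1)).$$
The operator $K(X,Z)$ vanishes if $X$ and $Z$ both lie in $\Pp$ or both
lie in $\Pp^{*}$. Since $\Lie=\Pp+\Pp^{*}+\C\kk$, it vanishes whenever
$X\in\g+\C\kk$. Every $X\in\Lie$ is congruent to
$\ov{X}(-1)+\ov{X^{*}}(-1)^{*}$ modulo $\g+\C\kk$. Therefore
\begin{equation}\label{eKR}
K(X,Z)=R(\ov{X^{*}},\ov{Z})-R(\ov{Z^{*}},\ov{X}).
\end{equation}

\begin{lem}\label{lcurv}
If $\hC$ is full, there is $\lambda\in\C$ such that
$$R(u,v)w=\lambda\big((u,v)w+(u,w)v\big)\qquad\mbox{for }u,v,w\in C.$$
\end{lem}

\begin{proof}
Define a weight-preserving operator $B$ on $C\otimes C$ by
$$(B(v\otimes w),u\otimes u')=(R(u,v)w,u').$$
By (\ref{etorsion}) and the Jacobi identity, the cyclic sum of
$K(X,X')\ov{X''}$ over $X,X',X''$ is zero. Taking $X=u(-1)^{*}$,
$X'=v(-1)$, $X''=w(-1)$, we get $R(u,v)w=R(u,w)v$. Thus $B$ vanishes on
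$\Lambda^{2}C$.

Let $Z\in\g$. Since $[\pi(Z),\pi(X)]=\pi([Z,X])$ for all $X\in\Lie$, we
have
$$[\pi(Z),K(X,X')]=K([Z,X],X')+K(X,[Z,X']).$$
In view of (\ref{etorsion}) and (\ref{eKR}), this gives
$$[\pi(Z),R(u,v)]=R(u,\pi(Z)v)-R(\pi(Z^{*})u,v),$$
which says that $B$ commutes with $\pi(Z)\otimes 1+1\otimes\pi(Z)$. By
Remark \ref{rdense}, $B$ commutes with $A\otimes 1+1\otimes A$ for every
homogeneous endomorphism $A$ of $C$. Taking for $A$ the projection onto
$E=C_{\le n}$, we see that $B$ preserves $E\otimes E$. There it
commutes with $\mathfrak{gl}(E)$, so it is a scalar on $S^{2}E$. As $n$
is arbitrary, $B(v\otimes w)=\lambda(v\otimes w+w\otimes v)$ for one
scalar $\lambda$.
\end{proof}

We call a vertex operator algebra $V$ {\em of CFT type} if
$V=\C\vac\oplus\bigoplus_{n\ge 1}V_{(n)}$.

\begin{de}\label{dreal}
A {\em realization} of $\hC$ of level $\lambda$ is a vertex operator
algebra $V$ of CFT type with a homomorphism $\hC\rightarrow V$ of
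conformal Lie algebras which sends $\kk$ to $\lambda\vac$, sends
$\omega$ to the conformal vector, and induces an isomorphism
$C\rightarrow V/\C\vac$.
\end{de}

\begin{prop}\label{pfull}
A full algebra $\hC$ has a realization $V$, which is unique, together
with its level $\lambda$, up to a unique isomorphism. If
$\lambda\ne 0$, then $V$ is simple and self-dual, and
$\hC\rightarrow V$ is an isomorphism. If $\lambda=0$, then $V$ has
central charge zero, and $\bigoplus_{n\ge 1}V_{(n)}$ is an ideal of $V$
which is irreducible as a $V$-module.
\end{prop}

\begin{proof}
Take $\lambda$ from Lemma \ref{lcurv}. By (\ref{eeps}) and (\ref{eKR}),
\begin{equation}\label{eKfull}
K(X,Z)w=\lambda\big(\epsilon([X,Z])w+(\ov{X^{*}},w)\ov{Z}
-(\ov{Z^{*}},w)\ov{X}\big).
\end{equation}
On $V=\C\vac\oplus C$ define
\begin{equation}\label{erho}
\begin{split}
\rho(X)\vac&=\lambda\epsilon(X)\vac+\ov{X},\\
\rho(X)w&=\lambda(\ov{X^{*}},w)\vac+\pi(X)w+\lambda\epsilon(X)w
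\qquad(w\in C).
\end{split}
\end{equation}
Then $\rho(\kk)=\lambda$. To check that $\rho$ is a representation, we
may assume $\epsilon(X)=\epsilon(Z)=0$. On $\vac$, the relation
$[\rho(X),\rho(Z)]=\rho([X,Z])$ is (\ref{eeps}) together with
(\ref{etorsion}). For $w\in C$ we have
$$\rho(X)\rho(Z)w=\lambda(\pi(Z^{*})\ov{X^{*}},w)\vac
+\lambda(\ov{Z^{*}},w)\ov{X}+\pi(X)\pi(Z)w.$$
By (\ref{etorsion}), the coefficient of $\vac$ in $[\rho(X),\rho(Z)]w$
is $\lambda(\ov{[X,Z]^{*}},w)$. By (\ref{eKfull}), its component in $C$
is $\pi([X,Z])w+\lambda\epsilon([X,Z])w$. This proves the relation.

The $\Lie$-module $V$ is generated by $\vac$, which is annihilated by
$\Pp$. So $V$ is a quotient module of $V_{\hC}(\lambda)$. The kernel is
stable under the modes of the generators and under $L(-1)$, hence it is
an ideal. Thus $V$ is a vertex operator algebra, and it is a
realization of level $\lambda$.

By (\ref{erho}), the invariant form of $V$ with $(\vac,\vac)=1$
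restricts to $\lambda(\cdot,\cdot)$ on $C$. If $\lambda\ne 0$, it is
nondegenerate. Every nonzero ideal then contains $\vac$, so $V$ is
simple and self-dual. If $\lambda=0$, then $\omega_{3}\omega=0$ in $V$
and $C$ is a submodule, which is irreducible by Remark \ref{rdense}.

Let $V'$ be a realization of level $\lambda'$. Identify it with
$\C\vac\oplus C$. Comparing weights, we see that $\Lie$ acts on it by
(\ref{erho}), with $\lambda'$ in place of $\lambda$ and with some linear
map $\pi'$ in place of $\pi$, where $\pi'=\pi$ on $\Pp+\C\kk$. So
$$D(\ov{X}\otimes w)=(\pi'(X)-\pi(X))w$$
defines a weight-preserving map $D:C\otimes C\rightarrow C$. As $\g$
preserves both $\C\vac$ and $C$, the map $D$ commutes with $\g$. For
every $n$, some element of $\g$ acts as the identity on $C_{\le n}$.
Hence $2D=D$, and $\pi'=\pi$. The calculation above now shows that
(\ref{eKfull}) also holds with $\lambda'$, so $\lambda'=\lambda$. Thus
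$V'=V$ as a quotient of $V_{\hC}(\lambda)$.
\end{proof}

\section{Relations among matrix coefficients and linear growth}
In this section we prove:

\begin{thm}\label{tlinear}
If $C$ is simple and $\hC$ is not full, then $\dim C_{(n)}=O(n)$.
\end{thm}

Throughout the section we assume the hypotheses of the theorem. Since
$T\in\Pp$, the $\Pp$-module $C$ is irreducible. Its endomorphisms
preserve the finite-dimensional spaces $C_{(n)}$, so they are scalars,
and Jacobson's density theorem applies. Unless stated otherwise,
$u_{n}$ with $n\ge 0$ denotes an operator on $C$.

Call a graded subspace $E\subset C$ {\em large} if
$\dim C_{(n)}/E_{(n)}=O(n)$. Finite intersections of large subspaces
are large, and so are their preimages under homogeneous operators. For
$f=\sum f_{mn}x_{1}^{m}x_{2}^{n}\in\C[x_{1},x_{2}]$ and an operator $A$
on $C$, set
$$S(f;A)=\sum f_{mn}\,\omega_{m}A\,\omega_{n},\qquad S(f)=S(f;1).$$
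Let $J^{k}$ be the ideal of $\C[x_{1},x_{2}]$ generated by
$(x_{1}-x_{2})^{k}$. By (\ref{evir}), the space $S(J^{k})$ is stable
under commutators with $\sll$. Its common kernel in $C$ is therefore an
$\sll$-submodule.

\begin{prop}\label{plarge}
For some $N\ge 1$, the common kernel $G$ of $S(J^{N})$ is large.
\end{prop}

\begin{proof}
As $\g$ is graded, there is a nonzero $\tau=\sum c_{i}\otimes b_{i}$ of
some degree $d$ with $\varphi_{\tau}(\g)=0$. Then
$\varphi_{\tau}(a[m])=0$ for all $m$ if $a\in Q_{h}$ and $h>|d|$. Apply
Lemma \ref{lcasimir} to a polynomial vanishing at $0$ and at $h(h-1)$
for $h\le|d|$. Replacing $\tau$ by $\tau'$, we may assume that
$\varphi_{\tau}(\Lie)=0$.

Choose $r$ with all $b_{i},c_{i}\in C_{\le r}$, and set
$$E_{h}=\{y\in Q_{h}\;|\;y[n]C_{\le r}=0\mbox{ in }\hC
\mbox{ for all }n\ge 0\}.$$
The codimension of $E_{h}$ in $Q_{h}$ is at most
$(1+\dim C_{\le r})^{2}$. So $E=\bigoplus_{h}\C[T]E_{h}$ is a large
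$\sll$-submodule. For $y\in E_{h}$, $n\in\Z$ and $X\in\Lie$, we have
$$\varphi_{\tau}(X\,y[n])=\varphi_{\tau}(y[n]\,X).$$
The left side is zero for $n\ge 0$. The right side is zero for
$n\le 0$, since $y[-n]c_{i}=0$. Thus both sides are always zero.

Let $M'\subset M$ be spanned by the vectors $y_{n}u$ with $y\in E$,
$u\in C$, $n\in\Z$. The iterate formula now gives
$\sum_{i}(c_{i},Y(v,x)b_{i})=0$ for $v\in M'$. We use (\ref{erotate})
with $x=-x_{0}^{-1}$. Expand
$$\sum_{i}e^{L(1)/x_{0}}(-x_{0}^{2})^{L(0)}b_{i}\otimes
e^{-L(1)/x_{0}}c_{i}=\sum_{j}\alpha_{j}x_{0}^{k_{j}}\,b'_{j}\otimes c'_{j},$$
where the $(b'_{j},c'_{j})$ are distinct pairs of vectors from a
homogeneous basis of $C$ and the $\alpha_{j}$ are nonzero scalars. Each
pair occurs with a single exponent, $k_{j}=\wt b'_{j}+\wt c'_{j}+d$. The
sum is nonempty because the operators applied to $\tau$ are invertible.
By (\ref{erotate}), all coefficients of
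$$\sum_{j}\alpha_{j}x_{0}^{k_{j}}Y(b'_{j},x_{0})c'_{j}$$
are orthogonal to $M'$. On the other hand, if $v\in M$ is orthogonal to
$M'$, then (\ref{erotate}) gives $(u,Y(v,x)y)=0$ for $u\in C$,
$y\in E$. Hence
$$\sum_{j}\alpha_{j}x_{0}^{k_{j}}
\big(u,Y(Y(b'_{j},x_{0})c'_{j},x_{2})y\big)=0.$$
Increase all $k_{j}$ by the same integer, so that $k_{j}$ exceeds the
order of locality of $b'_{j}$ and $c'_{j}$. Then
\begin{equation}\label{erelation}
\sum_{j}\alpha_{j}(x_{1}-x_{2})^{k_{j}}
\big(u,Y(b'_{j},x_{1})Y(c'_{j},x_{2})y\big)=0
\qquad(u\in C,\ y\in E).
\end{equation}
Indeed, the left side is a Laurent polynomial, and by associativity the
substitution $x_{1}=x_{2}+x_{0}$ turns it into the preceding expression.

Define a linear map $\Phi$ from $(C\otimes C)[x_{1},x_{2}]$ to operators
on $C$ by $\Phi(x_{1}^{m}x_{2}^{n}\,b\otimes c)=b_{m}c_{n}$. Let
$\Sigma$ be the set of all $\sigma$ for which the operators
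$\Phi(p\sigma)$, $p\in\C[x_{1},x_{2}]$, annihilate a common large
subspace. It is a $\C[x_{1},x_{2}]$-submodule. Multiplying
(\ref{erelation}) by polynomials and taking residues, we find
$$\sigma_{0}=\sum_{j}\alpha_{j}(x_{1}-x_{2})^{k_{j}}\,b'_{j}\otimes c'_{j}
\in\Sigma.$$
For $e\in C$ and $q\in\C[x_{1},x_{2}][t]$, consider the
$\C[x_{1},x_{2}]$-linear operator
$$D_{e,q}=\sum_{i\ge 0}\frac{1}{i!}
\left(q^{(i)}(x_{1})\,e_{i}\otimes 1+q^{(i)}(x_{2})\,1\otimes e_{i}\right),$$
where the derivatives are taken in $t$. By (\ref{ecomm}),
$[e_{k},\Phi(\sigma)]=\Phi(D_{e,t^{k}}\sigma)$. So $\Sigma$ is stable
under $D_{e,t^{k}}$, and hence under every $D_{e,q}$.

Now invert $x_{1}-x_{2}$. By the Chinese remainder theorem, finitely
many derivatives of $q$ at $t=x_{1}$ and at $t=x_{2}$ can then be
prescribed independently. It follows that
$\Sigma[(x_{1}-x_{2})^{-1}]$ is stable under all $e_{i}\otimes 1$ and
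$1\otimes e_{i}$. Applying the density theorem to each tensor factor of
$\sigma_{0}$, we conclude that it contains $\omega\otimes\omega$. Thus
$(x_{1}-x_{2})^{N}\omega\otimes\omega\in\Sigma$ for some $N\ge 1$.
\end{proof}

Fix $N$ and $G$, and write $G=\bigoplus_{h}\C[T]G_{h}$ with
$G_{h}\subset Q_{h}$. {\em For the rest of the section suppose, for a
contradiction, that $\dim C_{(n)}$ is not $O(n)$.}

Consider the algebra of finite sums of homogeneous operators on $C$.
The homogeneous operators with large kernel, that is, those whose rank
on $C_{(n)}$ is $O(n)$, span a graded two-sided ideal. We denote
congruence modulo this ideal by $\equiv$. We have $1\not\equiv 0$, the
operator $L(0)=\omega_{1}$ is invertible, and
\begin{equation}\label{esmall}
S(f)\equiv 0\qquad\mbox{for }f\in J^{N}.
\end{equation}

\begin{lem}\label{lfaithful}
{\rm (a)} If $u\in C$ and $u_{n}\equiv 0$ for all $n\ge 0$, then $u=0$.

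{\rm (b)} If $a\in Q_{l}$ with $l\ge 2$ and $a_{0}\equiv 0$, then $a=0$.
\end{lem}

\begin{proof}
The vectors $u$ as in (a) form a $\Pp$-submodule, because
$(e_{j}u)_{n}=\sum_{i}(-1)^{i}\binom{j}{i}[e_{j-i},u_{n+i}]$. This
submodule does not contain $\omega$, so it is zero. In (b) we have
$(a_{0}\omega)_{n}=[a_{0},\omega_{n}]\equiv 0$, so $a_{0}\omega=0$. Skew
symmetry gives $a_{0}\omega\in(l-1)Ta+T^{3}C$, whence $a=0$.
\end{proof}

For $k\ge 0$, let $\Oo_{k}$ be the space of operators $A$ such that
$S(f;A)\equiv 0$ for all $f\in J^{k}$. One may think of its elements as
differential operators of bounded order. We shall show that one space
$\Oo_{k}$ contains the operators of $\g_{l}$ for all $l\ge 2$.

For $v\in C$, define a linear map $\Theta_{v}$ on $\C[x_{1},x_{2},t]$ by
$$\Theta_{v}(x_{1}^{m}x_{2}^{n}t^{j})=[\omega_{m},[\omega_{n},v_{j}]].$$
Applying (\ref{ecomm}) twice, we get
\begin{equation}\label{etheta1}
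\Theta_{v}\big(p(x_{1}-t,x_{2}-t)\,t^{j}\big)=(S(p)v)_{j}
\qquad\mbox{for }p\in\C[x_{1},x_{2}].
\end{equation}
Expanding the commutators and using (\ref{esmall}), we get
\begin{equation}\label{etheta2}
\Theta_{v}(f\,t^{j})\equiv-S(f;v_{j})-S(\tilde{f};v_{j})
\qquad\mbox{for }f\in J^{N},
\end{equation}
where $\tilde{f}(x_{1},x_{2})=f(x_{2},x_{1})$.

\begin{lem}\label{lorder}
If $y\in G$ and $j\ge 0$, then $y_{j}\in\Oo_{3N}$.
\end{lem}

\begin{proof}
By (\ref{etheta1}), $\Theta_{y}$ vanishes on the ideal generated by
$(x_{1}-x_{2})^{N}$. So $S(f;y_{j})\equiv-S(\tilde{f};y_{j})$ for
$f\in J^{N}$, by (\ref{etheta2}). Define a linear map $W$ on
$\C[x_{0},x_{1},x_{2}]$ by
$$W(x_{0}^{l}x_{1}^{m}x_{2}^{n})=\omega_{l}\omega_{m}y_{j}\omega_{n}.$$
By (\ref{esmall}), $W\equiv 0$ on multiples of $(x_{0}-x_{1})^{N}$. If
$F$ is a multiple of $(x_{1}-x_{2})^{N}(x_{0}-x_{2})^{N}$, then
$W(F)\equiv-W(F(x_{0},x_{2},x_{1}))\equiv 0$. The sum of these two
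ideals contains $(x_{1}-x_{2})^{3N}$. For $f\in J^{3N}$ we thus have
$L(0)S(f;y_{j})=W(x_{0}f)\equiv 0$, and $L(0)$ is invertible.
\end{proof}

\begin{lem}\label{lproduct}
Let $A\in\Oo_{k}$ be homogeneous, and let $U\subset\Oo_{k}$ be a
finite-dimensional subspace stable under commutators with $\sll$. Then
$AU\subset\Oo_{2k}$.
\end{lem}

\begin{proof}
Let $A'\in U$. The linear map
$x_{1}^{m}x_{0}^{l}x_{2}^{n}\mapsto\omega_{m}A\omega_{l}A'\omega_{n}$ is
$\equiv 0$ on multiples of $(x_{1}-x_{0})^{k}$ and on multiples of
$(x_{0}-x_{2})^{k}$, hence on multiples of $(x_{1}-x_{2})^{2k}$. In
particular,
\begin{equation}\label{emiddle}
S(f;A\,L(j)A')\equiv 0\qquad\mbox{for }f\in J^{2k},\ j=0,\pm 1.
\end{equation}
For any polynomial $f$, define
$$\Xi_{f}:U\otimes C\rightarrow C,\qquad A'\otimes v\mapsto S(f;AA')v.$$
We use $\equiv$ for such maps in the same sense as before. Let $e_{j}$
be the action of $L(j)$ on $U\otimes C$. Move $L(j)$ to the right in
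(\ref{emiddle}), using (\ref{evir}). With
$\partial=\partial/\partial x_{2}$ we obtain, for $f\in J^{2k}$,
$$\Xi_{f}e_{-1}\equiv\Xi_{\partial f},\qquad
\Xi_{f}e_{0}\equiv\Xi_{x_{2}\partial f-f},\qquad
\Xi_{f}e_{1}\equiv\Xi_{x_{2}^{2}\partial f-2x_{2}f}.$$
These relations also apply to $x_{2}f$. Eliminating the derivatives
gives
$$\Xi_{x_{2}f}\,e_{-1}\equiv\Xi_{f}(e_{0}+2),\qquad
\Xi_{f}\,e_{1}\equiv\Xi_{x_{2}f}(e_{0}-2).$$
Therefore
$$\Xi_{f}\,e_{1}e_{-1}\equiv\Xi_{x_{2}f}\,e_{-1}(e_{0}-1)
\equiv\Xi_{f}(e_{0}+2)(e_{0}-1).$$
As $[e_{1},e_{-1}]=2e_{0}$, this says that $\Xi_{f}(\Delta-2)\equiv 0$.

The $\sll$-module $U\otimes\C[T]Q_{h}$ has a finite filtration by Verma
modules of lowest weights $h+s$, where $s$ runs over the weights of
$U$. So $\Delta-2$ is invertible on it for all but finitely many $h$.
The remaining summands have bounded total dimension in each degree.
Hence $\Xi_{f}\equiv 0$.
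\end{proof}

\begin{lem}\label{lvanish}
With $k=6N$, we have $S(f)=0$ on $C$ for all $f\in J^{k}$.
\end{lem}

\begin{proof}
Fix $l\ge 2$. We claim that $Q_{l}$ is spanned by the vectors
$$z_{l}(a,b)\qquad\mbox{with }a\in G_{h},\ b\in G_{h'},\ h,h'\ge l,\
|h-h'|<l.$$
Let $c\in Q_{l}$ be orthogonal to all of them. By Lemma
\ref{ltriangle}, $\gamma(a,c,b)=0$ for these $a,b$. Apply
(\ref{ezero}) to $c_{0}b$. For $b\in G_{h'}$ with $h'\ge l$, it shows
that $c_{0}b$ is orthogonal to
$$G'=\bigoplus_{h\ge l}\C[T]G_{h};$$
the components with $|h-h'|\ge l$ vanish in any case. The orthogonal
complement of $G'$ is stable under $T$, and $c_{0}$ commutes with $T$.
So $c_{0}G'$ is orthogonal to $G'$. As $G'$ is large, $c_{0}\equiv 0$,
and $c=0$ by Lemma \ref{lfaithful}. This proves the claim.

By Lemmas \ref{lorder} and \ref{lproduct}, the space $[\g(a),\g(b)]$
acts by operators in $\Oo_{k}$ for the above $a,b$. By the claim and
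Lemma \ref{ltriangle}, the same is true of $\g_{l}$.

Now let $v\in Q_{l}$, $l\ge 2$. By (\ref{etheta2}),
$\Theta_{v}(f\,t^{j})\equiv 0$ for $f\in J^{k}$ and $j\le 2l-2$. Since
$\omega_{s}v=0$ in $C$ for $s>l$, formula (\ref{etheta1}) shows that
$\Theta_{v}$ vanishes on multiples of $(x_{2}-t)^{l+1}$. Modulo these,
every polynomial has degree at most $l\le 2l-2$ in $t$. Hence
$\Theta_{v}\equiv 0$ on all multiples of $(x_{1}-x_{2})^{k}$. By
(\ref{etheta1}) and Lemma \ref{lfaithful}, $S(J^{k})v=0$. For
$v\in Q_{1}$ this holds for reasons of weight. The common kernel of
$S(J^{k})$ is stable under $T$, so it is all of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tlinear}]
We derive a contradiction from Lemma \ref{lvanish}. Let $\hat{S}(f)$ be
defined like $S(f)$, with the operators $\omega_{n}$ now acting on
$\hC$. For $f\in J^{k}$ the image of $\hat{S}(f)$ lies in $\C\kk$, so
$\omega_{l}\hat{S}(f)=0$ for all $l\ge 0$. Let
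$$F=\sum F_{lmn}x_{0}^{l}x_{1}^{m}x_{2}^{n}
=(x_{0}-x_{1})(x_{0}-x_{2})^{k}(x_{1}-x_{2})^{k}p(x_{1},x_{2}).$$
Then both $\sum F_{lmn}\omega_{l}\omega_{m}\omega_{n}$ and
$\sum F_{lmn}\omega_{m}\omega_{l}\omega_{n}$ vanish on $\hC$. By
(\ref{evir}), their difference is $2\hat{S}((x_{1}-x_{2})^{2k}p)$. Thus
$\hat{S}(J^{2k})=0$.

For $a\in Q_{h}$ with $h\ge 2k$, the three-point function in $M$ is
$$(\vac,Y(\omega,x_{1})Y(\omega,x_{2})a)
=\pm\gamma(\omega,\omega,a)\,(x_{1}-x_{2})^{h-4}(x_{1}x_{2})^{-h}.$$
Since $2k+h-4\le 2h-2$, the Laurent polynomial
$(x_{1}-x_{2})^{2k+h-4}(x_{1}x_{2})^{-h}$ contains a monomial in which
both exponents are negative. As $\hat{S}(J^{2k})a=0$, we must have
$\gamma(\omega,\omega,a)=0$.

Consequently $\varphi_{\omega\otimes\omega}$ vanishes on $\g_{h}$ for
$h\ge 2k$. Let $\psi$ be the functional on $\g$ which equals
$\varphi_{\omega\otimes\omega}$ on $\g_{2}$ and vanishes on the other
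$\g_{h}$. It is the composite of $\varphi_{\omega\otimes\omega}$ with a
polynomial in $\Delta$. By Lemma \ref{lcasimir},
$\psi=\varphi_{\tau'}|_{\g}$ for some
$\tau'\in C_{\le r}\otimes C_{\le r}$. For $h\ge 2$ consider the
bilinear form
$$\beta_{h}(a,b)=\psi([a[1],b[-1]])\qquad(a,b\in Q_{h}).$$
It depends on $a$ only through the restriction of $a[1]$ to
$C_{\le r+1}$. So its rank is bounded independently of $h$.

We now compute $\beta_{h}$. Up to a scalar there is one $\sll$-map from
the tensor square of the simple module of dimension $2h-1$ to the
adjoint module. Its zero-weight coordinate is
$X\otimes Z\mapsto\langle[L(0),X],Z\rangle$, where
$\langle\cdot,\cdot\rangle$ is the invariant pairing. This coordinate is
nonzero on the product of nonzero vectors of weights $-1$ and $1$.
Together with Lemma \ref{ltriangle}, this shows that the
$\g_{2}$-component of $[a[1],b[-1]]$ is $z_{2}(a,b)[0]$ times a nonzero
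constant depending only on $h$. For $z\in Q_{2}$ we have
$\psi(z[0])=\gamma(\omega,z,\omega)=\pm 2(\omega,z)$. Also,
$$(\omega,z_{2}(a,b))=\kappa\,\gamma(\omega,a,b)
=\pm\kappa\,\gamma(a,\omega,b)=\pm\kappa h\,(a,b).$$
Thus $\beta_{h}$ is nondegenerate, and $\dim Q_{h}$ is bounded. Then
$\dim C_{(n)}=\sum_{h\le n}\dim Q_{h}=O(n)$, contrary to our
supposition.
\end{proof}

\section{Simple conformal Lie algebras and permutation orbifolds}
In this section we combine the two cases and we draw some consequences.
Our main result is:

\begin{thm}\label{tmain}
Let $\hC$ be a nondegenerate conformal Lie algebra of CFT type such that
$C=\hC/\C\kk$ is simple. Then exactly one of the following holds.
\begin{enumerate}
\item[\rm(1)] $\dim C_{(n)}=O(n)$.
\item[\rm(2)] $\hC$ has a realization $V$, so that $C\cong V/\C\vac$ as
a conformal Lie algebra.
\end{enumerate}
In case {\rm(2)} the realization and its level are unique, and there is
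$\varepsilon>0$ with $\dim C_{(n)}\ge e^{\varepsilon\sqrt{n}}$ for all
large $n$. Moreover, either $V$ is simple and self-dual and
$\hC\cong V$, or $V$ has central charge zero and has an ideal of
codimension one which is an irreducible $V$-module.
\end{thm}

\begin{proof}
If (1) fails, then $\hC$ is full by Theorem \ref{tlinear}, and
Proposition \ref{pfull} gives (2), the uniqueness and the last
assertion. Suppose that (2) holds. As $\omega\ne 0$ in $V$, the Virasoro
module generated by $\vac$ has a nontrivial irreducible highest weight
subquotient. By the character formulas of Feigin and Fuchs \cite{ff},
the graded dimensions of such a module are at least
$e^{\varepsilon\sqrt{n}}$ for some $\varepsilon>0$ and all large $n$.
In particular (1) fails.
\end{proof}

\begin{rem}
All the possibilities occur. The Virasoro conformal algebra and the
algebras $W_{\infty}$ and $W_{1+\infty}$ of \cite{prs} belong to case
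(1).

Let $V\ne\C\vac$ be a simple self-dual vertex operator algebra of CFT
type. With $\kk=\vac$, it is a nondegenerate conformal Lie algebra of
CFT type. By \cite{da}, a noncommutative simple vertex algebra is simple
modulo its center as a conformal Lie algebra, and here the center is
$\C\vac$. So every such $V$ appears in case (2), and Theorem
\ref{tmain} is a converse to D'Andrea's theorem.

For level zero, take the universal Virasoro vertex algebra over the
ring $\C[c]$, and let $I$ be the kernel of its homomorphism to $\C$
with $c\mapsto 0$ and $\omega\mapsto 0$. Then $\hC=I/cI$, with $\kk$
the class of $c\vac$, is of CFT type. Here $C$ is the irreducible
Virasoro module of central charge $0$ and lowest weight $2$, and the
central term is its contravariant form. The realization is the
universal Virasoro vertex operator algebra of central charge zero.
\end{rem}

Formula (\ref{erho}) expresses every normally ordered product, and the
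central charge, in terms of the singular operator products. This has the
following consequence for the equivariant structures of \cite{li-g}.

\begin{coro}
Let $\hC$ be as in case {\rm(2)}, with realization $V$. Every
automorphism of $\hC$ fixing $\omega$ and $\kk$ induces an automorphism
of the vertex operator algebra $V$. Let $\Gamma$ be a finite group of
such automorphisms and $\phi:\Gamma\rightarrow\C^{\times}$ a
homomorphism. Then the operators $R_{g}=\phi(g)^{-L(0)}g$, which make
$\hC$ a $\Gamma$-conformal Lie algebra, make $V$ a $\Gamma$-vertex
algebra.
\end{coro}

\begin{proof}
Composing $\hC\rightarrow V$ with such an automorphism gives another
realization, so the first assertion follows from uniqueness. The second
then follows from
$\alpha^{L(0)}Y(v,x)\alpha^{-L(0)}=Y(\alpha^{L(0)}v,\alpha x)$ for
$\alpha\in\C^{\times}$.
\end{proof}

Finally, we identify the vertex algebras generated by $\hC$ at the
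positive integral multiples of its level. For a given vertex operator
algebra $V$, the description of the single-particle generators used
below is standard (cf. \cite{gg}).

\begin{coro}\label{corb}
Let $\hC$ be as in case {\rm(2)}, with realization $V$ of level
$\lambda\ne 0$. For every positive integer $N$, the simple quotient of
$V_{\hC}(N\lambda)$ is the permutation orbifold
$(V^{\otimes N})^{S_{N}}$.
\end{coro}

\begin{proof}
For $v\in V$ let $\hat{v}\in V^{\otimes N}$ be the sum of the $N$ copies
of $v$ in the tensor factors. The map $v\mapsto\hat{v}$ is a
homomorphism of conformal Lie algebras sending $\vac$ to $N\vac$. It
induces a homomorphism
$V_{\hC}(N\lambda)\rightarrow(V^{\otimes N})^{S_{N}}$.

Let $F_{j}$ be the span of the symmetrizations of the tensors
$v^{1}\otimes\cdots\otimes v^{j}\otimes\vac\otimes\cdots\otimes\vac$.
For $j<N$, the operator $\hat{v}_{-1}$ sends such a symmetrization,
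modulo $F_{j}$, to a nonzero multiple of the symmetrization with the
further factor $v$. By induction on $j$ the homomorphism is onto. The
invariant form of $V^{\otimes N}$ is nondegenerate and
$S_{N}$-invariant, so it is nondegenerate on the fixed points. Hence
the orbifold is simple.
\end{proof}

Thus a simple linear $W$-algebra, in the sense of Theorem \ref{tmain},
with superlinear growth and nonzero level is always the single-particle
algebra of a family of permutation orbifolds.

\end{document}
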